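# Extinction at criticality and sharpness of the phase transition for measure-valued SIR epidemics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be super-Brownian motion in dimension $d=2$ or $3$, with drift $\theta$, killed at a rate equal to its own local time. Lalley, Perkins and Zheng found a critical value $\theta_c\in(0,\infty)$ below which $X$ dies out and above which it can survive. We prove that $X$ dies out at $\theta_c$ and that the survival probability is locally Hölder continuous in $\theta$. We also show that the transition is sharp on both sides. The logarithm of the probability of a finite outbreak of size greater than $v$ has order $-v$ below $\theta_c$, order $-\log v$ at $\theta_c$, and order $-v^{(d-1)/d}$ above $\theta_c$. For every $\theta>\theta_c$, a surviving epidemic spreads at linear speed.

## 1. Introduction

### 1.1. The measure-valued epidemic

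In an SIR epidemic, an individual who has been infected once cannot be infected again. Lalley and Zheng (2010) studied such epidemics among villages of $N$ individuals placed at the sites of $\mathbb Z^d$. Near criticality, the rescaled infected population converges as $N\to\infty$ to a continuous measure-valued process $X$. With transmission rate $\theta\in\mathbb R$, the limit solves the martingale problem

$$X_t(\varphi)=\mu(\varphi)+\int_0^tX_s\big(\tfrac12\Delta\varphi+\theta\varphi-L_s\varphi\big)\,ds+M_t(\varphi),\qquad\varphi\in C_c^2(\mathbb R^d).\tag{1.1}$$

Here $L_t$ is the density of $\int_0^tX_s\,ds$, and $M(\varphi)$ is a continuous martingale with $[M(\varphi)]_t=\int_0^tX_s(\varphi^2)\,ds$.

Throughout, $d\in\{2,3\}$, and we keep the hypothesis of Lalley, Perkins and Zheng (2014), cited below as LPZ.

**Assumption 1.1.** The measure $\mu$ is nonzero, finite and compactly supported. The function $\int_0^t(\mu*p_s)(x)\,ds$, where $p_s$ is the heat kernel, is continuous on $[0,\infty)\times\mathbb R^d$.

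Under this assumption, (1.1) determines a unique law $P_\theta$, and $L$ is jointly continuous. The process *dies out* if $X_t=0$ for some $t$, and *survives* otherwise. Write $\Psi(\theta)$ for the survival probability.

The main theorem of LPZ, conjectured by Mueller and Tribe (2011), gives $\theta_c=\theta_c(d)\in(0,\infty)$ such that $\Psi(\theta)=0$ for $\theta<\theta_c$ and $\Psi(\theta)>0$ for $\theta>\theta_c$. It leaves the case $\theta=\theta_c$ open.

### 1.2. Main results

Put $|X_t|=X_t(1)$, and define

$$Z_t=\int_0^t|X_s|\,ds,\qquad\rho_t=\sup\{|x|:L_t(x)>0\},\qquad\zeta=\inf\{t:X_t=0\}.$$

Thus $Z=Z_\infty$, $\rho=\rho_\infty$ and $\zeta$ are the size, radius and duration of the outbreak.

**Theorem 1.2.** *At $\theta=\theta_c$ the epidemic dies out almost surely. Hence it survives with positive probability if and only if $\theta>\theta_c$.*

*Moreover, there is $\alpha=\alpha(d)>0$ with the following property. For each $\Theta<\infty$ there are $c,C>0$, depending only on $d,\mu,\Theta$, such that for all $\theta,\theta'\in[-\Theta,\Theta]$ and $v\ge1$:*

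(a) $P_\theta(Z+\zeta+\rho>v,\ X\text{ dies out})\le Cv^{-\alpha}$;

(b) $|\Psi(\theta)-\Psi(\theta')|\le C|\theta-\theta'|^\alpha$;

(c) $\Psi(\theta)\ge c(\theta-\theta_c)$.

The next theorem gives the order of $\log P_\theta(v<Z<\infty)$ at every value of $\theta$.

**Theorem 1.3.** *For each $\theta$ there are $c,C>0$ such that for all large $v$:*

(a) *if $\theta<\theta_c$, then* $e^{-Cv}\le P_\theta(Z>v)\le e^{-cv}$;

(b) *if $\theta=\theta_c$, then* $c(v\log v)^{-1/2}\le P_\theta(Z>v)\le Cv^{-\alpha}$;

(c) *if $\theta>\theta_c$, then* $\exp(-Cv^{(d-1)/d})\le P_\theta(v<Z<\infty)\le\exp(-cv^{(d-1)/d})$.

LPZ proved that $X$ eventually leaves every compact set, and suggested that it survives as a travelling wave. We show that it grows at the rate this picture predicts.

**Theorem 1.4.** *For each $\theta>\theta_c$ there are $c,C>0$ such that, almost surely on survival, for all large $t$,*

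$$ct\le\rho_t\le Ct,\qquad ct^d\le Z_t\le Ct^d,\qquad|X_t|\ge ct^{d-1}.$$

Our exponent $\alpha$ is very small. We do not identify the true critical exponents, and we do not prove that $\rho_t/t$ converges.

### 1.3. Proof strategy

In the village model, the individuals ever infected form a bond percolation cluster. We bound the tail of its finite clusters, uniformly in $N$ and locally uniformly in $\theta$, and pass to the limit. This gives Theorem 1.2(a). Girsanov's formula then makes $\Psi$ continuous, so that $\Psi(\theta_c)=0$.

The difficulty is the uniformity in $N$. If one unit of time is $n$ generations, then one unit of length is $\sqrt n$ lattice steps. A single individual starts a macroscopic outbreak with probability of order $1/n$, so sets of $o(n)$ individuals are invisible in the limit.

An inequality of Feng (2026) compares a cluster containing a path with a fresh epidemic started from all the vertices of that path. On $\mathbb Z^d$ one applies it to the worst path. Here the worst path is useless, because a straight path of unit length has only $\sqrt n$ vertices.

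We show instead that, with high probability, every long *open* path contains a Cantor-like set built from clumps of order $n$ vertices. We call such a set a *seed*. The probability that a seed misses a nearby target satisfies two recursions across scales. The first shows that once this probability is small, it decays doubly exponentially. The second shows that until then, the one-arm probability decays as a power. Both alternatives make large finite clusters rare.

### 1.4. Relations with lattice percolation

Kozma and Nitzan (2024) reduced the absence of critical percolation on $\mathbb Z^d$ to an inequality on finite graphs. That inequality was proved in 2026 [Leder (2026), OpenAI (2026)], and Wu and Yang (2026) found a different route to the same conclusion. Feng (2026) proved polynomial decay of the critical one-arm probability, and reports an independent preprint of Demin. These results concern a fixed graph and give no control as $N\to\infty$.

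For range-$R$ percolation in dimensions two and three, Frei and Perkins (2016) and Hong (2021) found the order of the shift of the critical point, as predicted from LPZ. We know of no earlier treatment of (1.1) at $\theta_c$.

From Feng's paper we take Theorem 3.1, the symmetry argument of Lemma 3.4, and the idea of a second moment computation along a path. For the first two we use the formulations of Guo, Li and Zeng (2026), who also turn a variance bound into a recursion for the one-arm probability. Steering by parts of faces goes back to Grimmett and Marstrand (1990). What we add is the uniform control of open paths and clusters, the seeds, and a recursion over disjoint tubes that replaces the usual adaptive block exploration.

### 1.5. Plan of the paper

Section 2 collects facts about $X$ and links it to percolation. Section 3 contains the percolation estimates at unit scale, and Section 4 the renormalization. Theorem 1.2 is proved in Section 5, and Theorems 1.3 and 1.4 in Section 6.

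*Standing notation.* On $\mathbb R^d$, $|x|$ is the supremum norm, and $B(z,r)=\{x:|x-z|\le r\}$ is the cube of radius $r$.

*Conventions.* We fix $\Theta$ and assume $|\theta|\le\Theta$. The positive constants $c,C$ may change from line to line. Until Section 6 they depend only on $d,\mu,\Theta$. They never depend on the village size.

## 2. Preliminaries on the epidemic processes

### 2.1. The total mass

Taking $\varphi\equiv1$ in (1.1), as in Section 6.2 of LPZ, gives

$$|X_t|=|\mu|+\theta Z_t-\frac12\int L_t(x)^2dx+M_t(1),\qquad[M(1)]_t=Z_t=\int L_t(x)\,dx.\tag{2.1}$$

We use two facts from Lemma 2.15 of LPZ and its proof. First, almost surely, $X$ survives exactly when $Z=\infty$. Second, after a stopping time $\sigma$ the total mass is dominated by a Feller diffusion with drift $\theta$, so that

$$P_\theta(X_{\sigma+1}=0\mid\mathcal F_\sigma)\ge e^{-C|X_\sigma|}\quad\text{on }\{\sigma<\infty\}.\tag{2.2}$$

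Let $V_t$ be the Lebesgue measure of $\{L_t>0\}$.

**Lemma 2.1.** *Let $v\ge1$.*

(a) *With probability at least $1-e^{-v/2}$, we have $Z_t\le CV_t$ whenever $Z_t\ge v$.*

(b) $P_\theta(\zeta>4v+2,\ Z\le v)\le e^{-cv}$.

*Proof.* (a) By (2.1) and Cauchy–Schwarz,

$$Z_t^2\le V_t\int L_t^2\le2V_t\big(|\mu|+\theta Z_t+M_t(1)\big).$$

If $M_t(1)>Z_t\ge v$ for some $t$, then the supermartingale $\exp(M_t(1)-Z_t/2)$ exceeds $e^{v/2}$. This has probability at most $e^{-v/2}$.

(b) Consider the intervals $[2i,2i+1]$ with $0\le i<\lceil2v\rceil$. If $Z\le v$, at least $v$ of them contain a time at which $|X_t|\le1$. Apply (2.2) successively at the first such time in each. ∎

**Lemma 2.2.** *For $\varepsilon\in\mathbb R$, $v>0$ and $q>1$,*

$$|P_{\theta+\varepsilon}(Z>v)-P_\theta(Z>v)|\le(e^{\varepsilon^2v}-1)^{1/2},\tag{2.3}$$

$$P_{\theta+\varepsilon}(Z>v)\le e^{(q-1)\varepsilon^2v/2}P_\theta(Z>v)^{1-1/q}.\tag{2.4}$$

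*Proof.* By Lemma 2.1 and Theorem 2.2(a) of LPZ, the density of $P_{\theta+\varepsilon}$ with respect to $P_\theta$ on $\mathcal F_t$ is $\exp(\varepsilon M_t(1)-\varepsilon^2Z_t/2)$. Stop it when $Z_t$ first exceeds $v$. The stopped density has mean $1$ and $q$th moment at most $e^{q(q-1)\varepsilon^2v/2}$. Apply the Cauchy–Schwarz and Hölder inequalities to the event $\{Z_t>v\}$, and let $t\to\infty$. ∎

This change of measure is the analogue of one used for percolation by Newman (1986).

### 2.2. Discrete epidemics

For a large integer $k$, put $n=k^2$ and $N=k^{6-d}$. Our graph has vertex set $k^{-1}\mathbb Z^d\times\{1,\dots,N\}$. The first component of a vertex is its *location*. Distinct vertices are adjacent if their locations are equal or nearest neighbors. Edges are open independently with probability

$$p=p(\theta)=\frac{\lambda}{(2d+1)N},\qquad\lambda=1+\frac\theta n.$$

We always take $k$ large in terms of $d,\Theta$. In particular, $k\ge12$ and $\lambda\in[\frac12,2]$.

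Distances and diameters refer to locations. A subset of $\mathbb R^d$ also stands for the set of vertices located in it. A cube of radius $R\ge1$ contains at most $CR^dn^3$ vertices. Paths are self-avoiding, and the *length* of a path is its number of edges. As a path is extended, its diameter increases in steps of $1/k$, so it skips no integer.

Write $\mathcal C(I)$ for the union of the open clusters meeting a set $I$. Its $j$th *generation* consists of the vertices whose shortest open path to $I$ has length $j$. Let $X^k_t$ put mass $1/n$ at the location of each vertex of generation $\lfloor nt\rfloor$. Then $\int_0^\infty X^k_t\,dt$ puts mass $n^{-2}$ at each vertex of $\mathcal C(I)$.

Call a measure $\nu$ *regular* if it satisfies Assumption 2.10 of LPZ, a bound on the mass of small balls. For regular $\nu$, their Proposition 2.9 and Remark 2.13 give sets of $\lfloor n|\nu|\rfloor$ vertices, within distance $o(1)$ of the support of $\nu$, from which $X^k$ converges in law to the epidemic started at $\nu$.

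Strictly, this limit has positive constants, depending only on $d$, in front of the Laplacian and killing terms. A fixed linear change of the units of time, space and mass removes them and multiplies $\theta$ by a constant (LPZ, Lemma 2.27). All our statements keep their form under this change, so we suppress it.

Fix an integer $m$ such that $\mu$ is supported in $B(0,m/3)$ and $3/m\le|\mu|\le m/3$. Call $I$ *admissible* if $I\subset B(0,m)$ and $n/m\le|I|\le mn$.

**Lemma 2.3.** *There are random admissible sets $I_k$, independent of the edges, for which $X^k$ converges in law to $X$. With $\mathcal C_k=\mathcal C(I_k)$, the processes can be coupled so that:*

(a) *almost surely, $\liminf_k|\mathcal C_k|/n^2\ge Z$, and every open set meeting $\{L_\infty>0\}$ meets $\mathcal C_k$ for all large $k$;*

(b) $P(X\text{ dies out},\ |\mathcal C_k|=\infty)\to0$.

*Proof.* The laws obtainable as limits from random admissible sets form a convex, weakly closed set. This set is therefore closed under mixtures. It contains the law of the epidemic from any regular $\nu$ supported in $B(0,m/2)$ with $2/m\le|\nu|\le m/2$.

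Let $Q$ be the law of super-Brownian motion with drift $\theta$, started at $\mu$. By Theorem 2.2(a) of LPZ, the density of $P_\theta$ with respect to $Q$ on $\mathcal F_T$ is the Girsanov exponential with integrand $-L_s$. Define $P^\varepsilon$ using instead the integrand $-(L_s-L_\varepsilon)\mathbf 1_{\{s>\varepsilon\}}$.

Under $P^\varepsilon$, the process $X_{\varepsilon+\cdot}$ is conditionally an epidemic started at $X_\varepsilon$. This initial measure is regular almost surely (LPZ, Remark 2.12). It meets the above support and mass conditions with probability tending to one as $\varepsilon\to0$.

The two integrands differ by at most $\sup_xL_\varepsilon(x)$, which tends to $0$. So the densities converge in probability, and hence in $L^1$ by Scheffé's lemma. By path continuity, the law of $X_{\varepsilon+\cdot}$ under $P^\varepsilon$ converges weakly to $P_\theta$. This proves the first assertion.

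Now use Skorokhod's representation. The occupation measures up to any finite time converge almost surely, which gives (a).

By Lemma 3.5(a) below, a vertex starts an open path of length $n$ with probability at most $C/n$. Exploring up to generation $\lfloor nT\rfloor$ therefore gives

$$P(|X_T^k|\le\varepsilon,\ |\mathcal C_k|=\infty)\le C\varepsilon.$$

Also $P(X_T=0,\ |X_T^k|>\varepsilon)\to0$. Letting $\varepsilon\to0$ and $T\to\infty$ proves (b). ∎

## 3. Preliminaries on percolation

### 3.1. General inequalities

We use the Harris and BK inequalities freely; see Grimmett (1999). We write $A\leftrightarrow B$ if an open path, possibly of length zero, joins $A$ to $B$. The words "in $D$" restrict the path to $D$.

**Theorem 3.1** [Feng (2026), Section 2; Guo, Li and Zeng (2026), Lemma 2.1]. *Consider independent bond percolation on a finite graph, with arbitrary edge probabilities. Let $A,T$ be vertex sets and $o\notin A$ a vertex. On the event $\{o\leftrightarrow A\}$ one can choose, with auxiliary randomness, an open path $\Gamma$ from $o$ to $A$ such that*

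$$P(o\not\leftrightarrow T\mid\Gamma=\gamma)\le P(\gamma\not\leftrightarrow T)^{1/3}$$

*whenever $P(\Gamma=\gamma)>0$.*

On the right, $\gamma$ is a deterministic set of vertices. In the cited papers, $\Gamma$ lives in an auxiliary graph where each vertex is replaced by a chain of surely open edges. Projecting it and erasing loops can only increase the right side, which gives the form above.

**Corollary 3.2.** *Let $S,A,T$ be vertex sets in a finite graph. Let $G$ be an event on which every open path from $S$ to $A$ belongs to the family $\{\gamma:P(\gamma\not\leftrightarrow T)\le\eta\}$. Then*

$$P(G,\ S\leftrightarrow A,\ S\not\leftrightarrow T)\le\eta^{1/3}P(S\leftrightarrow A).$$

*Proof.* Join a new vertex $o$ to each vertex of $S$ by a surely open edge. Sum Theorem 3.1 over those values of $\Gamma$ whose part after $o$ belongs to the family. ∎

The next theorem is not needed for extinction at $\theta_c$.

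**Theorem 3.3.** *Consider percolation with parameter $p\in(0,1)$ on an infinite, connected, locally finite, transitive graph with critical probability $p_c$.*

(a) [Duminil-Copin and Tassion (2016)] *If $p>p_c$, then $P_p(|\mathcal C(a)|=\infty)\ge(p-p_c)/p$.*

(b) [Vanneuville (2023)] *Let $\xi>0$ and $\beta=E_p[1-e^{-\xi|\mathcal C(a)|}]$. If $p'\le p(1-\beta)$, then for all $j\ge1$,*

$$P_{p'}(|\mathcal C(a)|\ge j)\le(1-\beta)^{-1}e^{-\xi j}P_p(|\mathcal C(a)|\ge j).$$

We return to the village graph. For an integer $h\ge1$, let $E_a(h)$ be the event that $a$ is connected to a vertex at distance $h$. Put $\pi(h)=P(E_a(h))$ and $\pi(\infty)=\lim_h\pi(h)$.

A *facet* of $B(a,h)$ is a set

$$\{x:\sigma_i(x_i-a_i)=h,\quad0\le\sigma_j(x_j-a_j)\le h\text{ for all }j\},$$

where $1\le i\le d$ and $\sigma\in\{\pm1\}^d$. There are $g=d2^d$ facets, and they cover the boundary of the cube.

**Lemma 3.4** (Feng's symmetry argument). *Let $S$ be a finite nonempty vertex set, and choose a facet $\Phi_a$ of $B(a,h)$ for each $a\in S$. Let $U$ be the event that no $a\in S$ is connected to $\Phi_a$ in $B(a,h)$. With $Y=\sum_{a\in S}\mathbf 1_{E_a(h)}$,*

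$$P(U)^g\le g\,\frac{\sqrt{\operatorname{Var}Y}}{EY}.$$

*Proof.* Fix $a\in S$ and put $\Delta(F)=P(F)-P(F\mid E_a(h))$. By the Harris inequality, $\Delta\ge0$ on decreasing events. For decreasing $F,F'$ it follows that

$$\Delta(F\cap F')=\Delta(F)+\Delta(F')-\Delta(F\cup F')\le\Delta(F)+\Delta(F').$$

Apply to $U$ lattice symmetries that fix $a$ and carry $\Phi_a$ to each of the $g$ facets. The images $U_1,\dots,U_g$ are decreasing, and have the same probability and the same value of $\Delta$ as $U$. Their intersection is disjoint from $E_a(h)$. Thus

$$P(U)^g\le P\Big(\bigcap_iU_i\Big)=\Delta\Big(\bigcap_iU_i\Big)\le g\Delta(U).$$

Multiply by $P(E_a(h))$ and sum over $a$. The result is $P(U)^gEY\le-g\operatorname{Cov}(\mathbf 1_U,Y)\le g\sqrt{\operatorname{Var}Y}$. ∎

### 3.2. Estimates at unit scale

Let $W$ be the random walk with steps uniform on $\{0,\pm e_i/k\}$. Consider the open paths of length $j$ from a given vertex whose successive displacements form a sequence in a set $\mathcal W$. Their expected number is at most $\lambda^jP((W_0,\dots,W_j)\in\mathcal W)$. For $j\ge1$, prescribing the label of the last vertex gains a factor $1/N$. We use this path counting together with the standard bounds

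$$\lambda^j\le C\ \ (j\le2n),\qquad P(W_j=x)\le Cj^{-d/2},\qquad P(|W_j|\ge y)\le2d\,e^{-ny^2/(2j)}.$$

Let $H(j)$ be the probability that an open path of length $j$ starts at a given vertex.

**Lemma 3.5.** (a) *For $1\le j\le2n$, $H(j)\le C/j$.*

(b) *Let $1\le s\le n$. The probability that an open path of length at most $s$ leads from a given vertex to a vertex at distance at least $1/2$ is at most $Cs^{-1}e^{-cn/s}$.*

*Proof.* (a) A path of length $j+1$ from $a$ consists of an edge $ab$ and a path from $b$ that avoids $a$. For each $b$ this is an increasing event of probability at most $pH(j)$. By the Harris inequality and Taylor's formula,

$$H(j+1)\le1-(1-pH(j))^{(2d+1)N}\le\lambda H(j)-cH(j)^2.$$

Hence $1/H(j+1)\ge1/(\lambda H(j))+c$. Iterating gives $1/H(j)\ge c\sum_{i<j}\lambda^{-i}\ge cj$.

(b) By rounding up, we may assume that $s=2^J\le2n$. Let $\gamma_0,\dots,\gamma_t$ be such a path, and put

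$$t_j=2^j(\lfloor t/2^j\rfloor-1)^+,\qquad0\le j\le J.$$

Then $t_J=0$, $t_0=t-1$ and $t_j-t_{j+1}\in\{0,2^j,2^{j+1}\}$. If $t_j>0$, the path continues for at least $2^j$ steps after time $t_j$.

Since $|\gamma_{t_0}-\gamma_0|\ge1/4$, there is $j=J-i$, with $i\ge1$, such that $|\gamma_{t_j}-\gamma_{t_{j+1}}|\ge c2^{-i/4}$. For this $j$ there are at most $2^{i+1}$ choices of $(t_{j+1},t_j)$. Count the possible paths up to time $t_j$. The continuation uses other edges and has probability at most $H(2^j)\le C2^i/s$. The total is at most

$$\frac Cs\sum_{i\ge1}4^i\exp(-c2^{i/2}n/s)\le\frac Cse^{-cn/s}.\qquad∎$$

**Lemma 3.6.** (a) $\pi(1)\le C/n$.

(b) *If $a\ne b$, and $h>s\ge1$ are integers with $|a-b|\le s$, then*

$$P(E_a(h)\cap E_b(h))\le Cn^{-1}\pi(h-s).$$

(c) *For $R\ge1$ and any $a,z$, we have $E|\mathcal C(a)\cap B(z,R)|\le CnR^d$.*

*Proof.* Call a path *short* if its length is less than $n$ and its endpoints are at distance less than $1$. Let $F_a$ be the event that some open path from $a$ is not short. Lemma 3.5 gives $P(F_a)\le C/n$, and (a) follows.

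For (b), take open paths $\gamma,\gamma'$ realizing $E_a(h)$ and $E_b(h)$. If they are disjoint, then $F_a$ and $E_b(h)$ occur disjointly. Otherwise let $u$ be the first vertex of $\gamma$ on $\gamma'$. There are three cases.

- If $\gamma[a,u]$ is not short, then again $F_a$ and $E_b(h)$ occur disjointly.
- If $\gamma'[b,u]$ is not short, then $F_b$ and $E_a(h-s)$ occur disjointly.
- If both are short, then these two paths and a path realizing $E_u(h-1)$ are edge-disjoint.

Let $\tau(a,u)$ be the probability of an open path of length at most $n$ from $a$ to $u$. By BK, the probability in (b) is at most

$$\Big(\frac Cn+\sum_u\tau(a,u)\tau(b,u)\Big)\pi(h-s).$$

Since $a\ne b$, $d\le3$ and $N=n^{3-d/2}$, path counting gives

$$\sum_u\tau(a,u)\tau(b,u)\le\frac CN\sum_{j=1}^{2n}(j+1)j^{-d/2}\le\frac Cn.$$

For (c), open paths of length at most $2n$ reach at most $Cn$ vertices on average. A longer open path from $a$ to $b$ contains disjoint paths of length $n$ from both ends. By BK this has probability at most $H(n)^2\le C/n^2$. There are at most $CR^dn^3$ choices of $b$. ∎

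For admissible $I$, apply $P(Y>0)\ge(EY)^2/EY^2$ to $Y=\sum_{a\in I}\mathbf 1_{E_a(h)}$, using (b) with $s=2m$. Taking $h\to\infty$, and then $h=2R$ for an integer $R>m$, gives

$$P(|\mathcal C(I)|=\infty)\ge cn\pi(\infty),\qquad P(\mathcal C(I)\not\subset B(0,R))\ge c\,(n\pi(2R))^2.\tag{3.1}$$

The next lemma controls all open paths in a cube at once, although the cube has order $n^3$ vertices.

**Lemma 3.7.** *Let $0<\delta\le1$. The probability that some open path of diameter $1$ and length at most $\delta n$ meets $B(z,1)$ is at most $Ce^{-c/\delta}$.*

*Proof.* Such a path has a subpath in $B(z,2)$ whose endpoints are at distance $1$. The length of this subpath is at least $k$, and lies in $(s/2,s]$ for some $s=2^{-i}\delta n$ with $i\ge0$.

Its middle third contains at least $s/8$ vertices. Each of them starts two edge-disjoint open paths with lengths in $[s/6,s]$, and one of the two ends at distance at least $1/2$. By BK and Lemma 3.5, a given vertex has this property with probability at most $Cs^{-2}e^{-cn/s}$.

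Markov's inequality bounds the contribution of this value of $s$ by $C(n/s)^3e^{-cn/s}$. Now sum over $i$. ∎

Our last local estimate follows an argument of Nachmias and Peres (2008).

**Lemma 3.8.** *Let $a\in D$, let $2\le t\le n$ be an integer, and let $v>0$. The probability that the cluster of $a$ in $D$ has at most $v$ vertices and a nonempty $t$th generation is at most $Ct^{-1}e^{-ct^2/v}$.*

*Proof.* The event is empty if $v<t$. By Lemma 3.5(a), we may also assume that $v/t^2$ is smaller than any prescribed constant. Put $w=4v/t$, and choose a positive integer $s\le Cw$ with $wH(s)\le1/2$.

Call a generation *thin* if it has at most $w$ vertices. On our event, at least $t/4$ of the generations with index in $[t/2,t]$ are thin. Let $j_1$ be the first thin index that is at least $t/2$, and let $j_{i+1}$ be the first that is at least $j_i+s$. On our event, at least $t/(4s)$ of these selected generations are nonempty.

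Generation $j_1$ is nonempty with probability at most $C/t$. Given the exploration up to generation $j_i$, generation $j_{i+1}$ is nonempty with probability at most $wH(s)\le1/2$. The event thus has probability at most $Ct^{-1}2^{-t/(4s)}$. ∎

## 4. Renormalization

### 4.1. Seeds

We begin with a geometric fact, which fails in dimension one.

**Lemma 4.1.** *There is $c_0=c_0(d)>0$ with the following property. If $x_1,\dots,x_4\in B(0,4)$ have mutual distances at least $1/10$, then there are line segments $J_i\subset B(0,4)$, joining $x_i$ to $B(0,3/4)$, with mutual distances at least $c_0$.*

*Proof.* By comparing volumes, choose $w\in B(0,1/2)$ at distance at least $c(d)$ from each of the six lines $x_ix_j$. Put

$$J_i=\{w+t(x_i-w):1/20\le t\le1\}.$$

Each triangle $wx_ix_j$ has bounded sides and area bounded below. Hence the Euclidean distance from $x_i$ to the line $wx_j$ is bounded below. The distance from $J_i$ to that line, which contains $J_j$, is one twentieth as large. ∎

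Fix a multiple $K$ of $4$ with $K>\max(100,10/c_0)$, and put $r_\ell=K^\ell$. A small $\delta>0$ will be fixed in Section 4.3.

**Definition 4.2.** A *$0$-seed* is a set of $\lceil\delta n\rceil$ vertices with diameter at most $1$. An *$(\ell+1)$-seed* is a set of diameter at most $r_{\ell+1}$ that is the union of four $\ell$-seeds at mutual distances at least $r_{\ell+1}/10$.

Seeds are deterministic sets and need not be connected. Let $b_\ell$ be the supremum over $z$ of the probability that some open path of diameter $r_\ell$ meets $B(z,r_\ell)$ and contains no $\ell$-seed. This event depends only on edges in $B(z,2r_\ell)$.

**Lemma 4.3.** *For every $\varepsilon>0$ there is $\delta>0$, independent of $k$ and $\theta$, such that $b_\ell\le\varepsilon^{2^\ell}$ for all $\ell\ge0$.*

*Proof.* Write $r=r_\ell$ and $R=r_{\ell+1}$. A path of diameter $R$ has five vertices whose values in some coordinate are spaced $R/4$ apart. Through each of them take a subpath of diameter $r$. These subpaths are at mutual distances at least $R/4-2r\ge R/10$. So if the path contains no $(\ell+1)$-seed, two of the subpaths contain no $\ell$-seed.

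Cover $B(z,2R)$ by $(2K)^d$ cubes of radius $r$. The two corresponding vertices lie in cubes whose centers are more than $4r$ apart. By independence,

$$b_{\ell+1}\le(2K)^{2d}b_\ell^2.$$

Lemma 3.7 lets us choose $\delta$ with $(2K)^{2d}b_0\le\varepsilon$, and the claim follows by induction. ∎

**Lemma 4.4.** *Let $A_0,\dots,A_J\subset D$, where $D$ lies in a cube of radius $5r_{\ell+1}$. Suppose that, for each $t<J$, every $\ell$-seed $S'\subset D$ in the closed $2r_\ell$-neighborhood of $A_t$ satisfies*

$$P(S'\not\leftrightarrow A_{t+1}\text{ in }D)\le\eta.$$

*Then every $\ell$-seed $S\subset A_0$ satisfies*

$$P(S\not\leftrightarrow A_J\text{ in }D)\le J\eta^{1/3}+(5K)^db_\ell.$$

*Proof.* We work in $D$ and may assume $\eta\le1$. Let $G$ be the event that every open path of diameter $r_\ell$ contains an $\ell$-seed. Then $P(G^c)\le(5K)^db_\ell$. It suffices to show that

$$P(G,\ S\leftrightarrow A_t,\ S\not\leftrightarrow A_{t+1})\le\eta^{1/3}.$$

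If $\operatorname{dist}(S,A_t)\le r_\ell$, the hypothesis applies to $S$ itself. Otherwise every path from $S$ to $A_t$ has a final piece of diameter $r_\ell$. If the path is open and $G$ occurs, this piece contains a seed to which the hypothesis applies. Corollary 3.2 then gives the bound. ∎

### 4.2. Two recursions

Define

$$\eta_\ell=\sup P\big(S\not\leftrightarrow B(z,r_\ell)\text{ in }B(z,5r_\ell)\big),$$

where the supremum is over $z\in\mathbb R^d$ and $\ell$-seeds $S\subset B(z,4r_\ell)$. Define also

$$w_\ell=\sup_S\frac{\operatorname{Var}Y_S}{(EY_S)^2},\qquad Y_S=\sum_{a\in S}\mathbf 1_{E_a(r_{\ell+1}/2)},$$

where the supremum is over $\ell$-seeds.

**Proposition 4.5.** *There is $C_1\ge1$, depending only on $d$, such that for all $\ell\ge0$,*

$$\eta_{\ell+1}\le C_1\big(\eta_\ell^{1/3}+b_\ell\big)^4,\tag{4.1}$$

$$\eta_{\ell+1}\le C_1\big(w_\ell^{1/(6g)}+b_\ell\big).\tag{4.2}$$

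*Proof.* Write $r=r_\ell$ and $R=r_{\ell+1}$. Let $S=S_1\cup\dots\cup S_4$ be an $(\ell+1)$-seed in $B(z,4R)$.

*Proof of (4.1).* Choose a location $x_i$ in each $S_i$. Lemma 4.1, rescaled, gives segments $J_i\subset B(z,4R)$ from $x_i$ to $B(z,3R/4)$, at mutual distances greater than $10r$. Their closed $5r$-neighborhoods $D_i$ are disjoint subsets of $B(z,5R)$.

Divide $J_i$ by equally spaced points $x_i=y_0,\dots,y_{5K}$, so that $|y_t-y_{t+1}|\le r$. Put $A_t=B(y_t,r)$. Then $S_i\subset A_0$ and $A_{5K}\subset B(z,R)$. The $2r$-neighborhood of $A_t$ lies in $B(y_{t+1},4r)$, and $B(y_{t+1},5r)\subset D_i$. So Lemma 4.4 applies with $\eta=\eta_\ell$, and

$$P(S_i\not\leftrightarrow B(z,R)\text{ in }D_i)\le5K\eta_\ell^{1/3}+(5K)^db_\ell.$$

These four events are independent, which proves (4.1).

*Proof of (4.2).* Put $h=R/2$ and $D=B(z,5R)$. Choose integer vectors $s(0),\dots,s(7d)$ leading from $(8,\dots,8)$ to $(1,\dots,1)$, with one coordinate lowered by one at each step. Let

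$$A_t=\{x:|x_j-z_j|\le s_j(t)h+2rt\text{ for all }j\}.$$

Then $A_0=B(z,4R)$. Since $14dr\le R/2$, we have $A_{7d}\subset B(z,R)$.

Suppose that coordinate $i$ is lowered from $s(t)$ to $s(t+1)$, and let $a$ be within distance $2r$ of $A_t$. Then $B(a,h)\subset D$. Take the facet $\Phi_a$ in direction $i$ with every sign pointing toward $z$, breaking ties arbitrarily. Each $x\in\Phi_a$ satisfies

$$|x_i-z_i|\le\max(|a_i-z_i|-h,\ h),\qquad|x_j-z_j|\le\max(|a_j-z_j|,\ h)\quad(j\ne i).$$

Thus $\Phi_a\subset A_{t+1}$. By Lemma 3.4, the hypothesis of Lemma 4.4 holds with $\eta=(g\sqrt{w_\ell})^{1/g}$. Applying that lemma to $S_1$ proves (4.2). ∎

### 4.3. Power-law decay below a characteristic scale

Choose $\varepsilon_0>0$ with $16C_1\varepsilon_0^{1/12}\le1$. By Lemma 4.3, fix $\delta\le1$ so that

$$b_\ell\le\big(\varepsilon_0/(2C_1)\big)^{2^\ell}\quad\text{for all }\ell.\tag{4.3}$$

From now on $k$ is also large enough that $\delta n\ge3$. Define

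$$\ell_*=\ell_*(k,\theta)=\inf\{\ell\ge1:\eta_\ell\le\varepsilon_0\}\in\{1,2,\dots,\infty\}.$$

**Proposition 4.6.** *There is $\alpha_0=\alpha_0(d)>0$ such that $n\pi(r_\ell)\le Cr_\ell^{-\alpha_0}$ for all $\ell<\ell_*$.*

*Proof.* Put $u_\ell=(n\pi(r_\ell))^2$, and suppose that $\ell+1<\ell_*$. By (4.2) and (4.3),

$$w_\ell\ge\kappa:=\big(\varepsilon_0/(2C_1)\big)^{6g}.$$

We now bound $w_\ell$ from above. Fix an $\ell$-seed $S$, together with its decomposition into smaller seeds, and put $h=r_{\ell+1}/2$.

For $0\le j<\ell$, a fraction $3\cdot4^{j-\ell}$ of the ordered pairs $(a,b)\in S^2$ lie in the same $(j+1)$-seed but in different $j$-seeds. For such pairs $|a-b|>2r_j$, so independence gives $P(E_a(h)\cap E_b(h))\le\pi(r_j)^2$.

The pairs in a common $0$-seed form a fraction $4^{-\ell}$. By Lemma 3.6, they have probability at most $C/n^2$ off the diagonal and $C/n$ on it. The diagonal is a fraction at most $4^{-\ell}/(\delta n)$ of all pairs.

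Since $EY_S\ge|S|\pi(r_{\ell+1})$, we obtain

$$(1+\kappa)u_{\ell+1}\le(1+w_\ell)u_{\ell+1}\le\sum_{j<\ell}3\cdot4^{j-\ell}u_j+C_24^{-\ell}.\tag{4.4}$$

As $\sum_{i\ge1}3\cdot4^{-i}=1$, there is $\omega\in(1/4,1)$, depending only on $d$, such that

$$\sum_{i\ge1}3\cdot4^{-i}\omega^{-i-1}\le1+\kappa/2.$$

Take $C_3\ge8C_2/\kappa$ with $u_0\le C_3$, using Lemma 3.6(a). Induction in (4.4) gives $u_\ell\le C_3\omega^\ell$ for all $\ell<\ell_*$. Define $\alpha_0$ by $K^{-2\alpha_0}=\omega$. ∎

### 4.4. Finite clusters above the characteristic scale

If $\ell_*<\infty$, then (4.1), (4.3) and induction give

$$\eta_{\ell_*+j}\le\varepsilon_0^{(5/4)^j},\qquad j\ge0.\tag{4.5}$$

Indeed, if $x$ denotes the right side, then $b_{\ell_*+j}\le x$ and $\eta_{\ell_*+j+1}\le16C_1x^{4/3}\le x^{5/4}$.

We turn this bound on individual seeds into a statement about all clusters in a cube. Let $r=r_\ell$. Call $z$ a *dead end* if some cluster of the configuration restricted to $B(z,5r)$ has diameter at least $2r$, meets $B(z,2r)$, and misses $B(z,r)$.

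**Lemma 4.7.** $P(z\text{ is a dead end})\le Cb_\ell+Cr^d\eta_\ell^{1/6}$.

*Proof.* We work in $D=B(z,5r)$, and write $\mathcal C_D(a)$ for the cluster of $a$ there. Let $G$ be the event that every open path of diameter $r$ in $B(z,4r)$ contains an $\ell$-seed. Then $P(G^c)\le Cb_\ell$.

If $a\in B(z,3r)$, let $A_a$ be the set of vertices at distance $r$ from $a$. For other $a\in D$, let $A_a=B(z,2r)$. In either case, every path from $a$ to $A_a$ has an initial or final piece of diameter $r$ inside $B(z,4r)$.

Call $a$ *stuck* if $G$ occurs, $a\leftrightarrow A_a$ and $a\not\leftrightarrow B(z,r)$. By Corollary 3.2,

$$P(a\text{ is stuck})\le\eta_\ell^{1/3}\pi(1)\le C\eta_\ell^{1/3}/n.$$

If $G$ occurs and $z$ is a dead end, then every vertex of the responsible cluster is stuck. Therefore

$$P(G,\ z\text{ is a dead end})\le\sum_{a\in D}E\left[\frac{\mathbf 1\{a\text{ is stuck}\}}{|\mathcal C_D(a)|}\right].$$

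For stuck $a$, a shortest open path to $A_a$ contains a seed. So generation $\lceil\delta n\rceil-1$ of $\mathcal C_D(a)$ is nonempty.

Fix $\varepsilon\in(0,1]$. Split the expectation according to whether $|\mathcal C_D(a)|$ exceeds $\varepsilon n^2$ or lies in $(2^{-j-1}\varepsilon n^2,\,2^{-j}\varepsilon n^2]$ for some $j\ge0$. By Lemma 3.8, the sum is at most

$$Cr^dn^3\left(\frac{\eta_\ell^{1/3}}{\varepsilon n^3}+\sum_{j\ge0}\frac{2^j}{\varepsilon n^3}e^{-c2^j/\varepsilon}\right)\le Cr^d\left(\frac{\eta_\ell^{1/3}}{\varepsilon}+\varepsilon\right).$$

Optimizing over $\varepsilon$ proves the lemma. ∎

We can now use a contour argument like that of Kesten and Zhang (1990). It requires no uniqueness of large clusters.

**Proposition 4.8.** *There are $\ell_0=\ell_0(d,\Theta)$ and $\alpha_1=\alpha_1(d)>0$ with the following property. Let $\ell\ge\max(2\ell_*,\ell_0)$, $r=r_\ell$, $I\subset B(0,r)$ and $t\ge1$. Outside an event of probability at most $r^{-\alpha_1t}$, either $\mathcal C(I)$ is infinite, or it lies in $B(0,(t+3)r)$ and can be covered by at most $t^{d/(d-1)}+3^d$ cubes of radius $r$.*

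*Proof.* Since $\ell-\ell_*\ge\ell/2$, (4.5) gives $\eta_\ell\le\varepsilon_0^{(5/4)^{\ell/2}}$. By Lemma 4.7 and (4.3), each point is a dead end with probability at most $1/r$, provided $\ell_0$ is large.

Suppose that $\mathcal C(I)$ is finite. Its clusters of diameter less than $2r$ lie in $B(0,3r)$. Let $\mathcal C'$ be the union of the others, which we may assume is nonempty. Put

$$\mathcal K=\{y\in\mathbb Z^d:B(ry,r)\cap\mathcal C'\ne\varnothing\}.$$

This set is finite and connected, and contains $0$. If $y\notin\mathcal K$ is adjacent to $\mathcal K$, then $ry$ is a dead end. Indeed, $\mathcal C'$ has a vertex in $B(ry,2r)$. The cluster of that vertex in $B(ry,5r)$ either is its whole cluster or reaches the boundary of the cube, so it has diameter at least $2r$.

Let $\partial\mathcal K$ consist of the neighbors of $\mathcal K$ in the unbounded component of its complement, and put $s=|\partial\mathcal K|$. The set $\partial\mathcal K$ is connected when diagonal steps are allowed [Timár (2013)].

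Every line parallel to an axis that meets $\mathcal K$ also meets $\partial\mathcal K$. So each projection of $\mathcal K$ onto a coordinate hyperplane has at most $s$ points. Since $\mathcal K$ is connected, $\operatorname{diam}\mathcal K<s$. By the Loomis–Whitney inequality, $|\mathcal K|\le s^{d/(d-1)}$. The conclusion therefore holds unless $s\ge t$.

The set $\partial\mathcal K$ contains one of $e_1,2e_1,\dots,se_1$, so it has at most $C^s$ possible values. Dead-end events indexed by one residue class modulo $11\mathbb Z^d$ are independent. The exceptional probability is thus at most

$$\sum_{s\ge t}C^sr^{-s/11^d}\le r^{-t/12^d},$$

after increasing $\ell_0$ if necessary. ∎

### 4.5. The uniform tail bound

**Proposition 4.9.** *There is $\alpha=\alpha(d)\in(0,1/2]$ such that, for all large $k$, all $|\theta|\le\Theta$, all admissible $I$ and all $R,v\ge1$,*

$$P\big(|\mathcal C(I)|<\infty,\ \mathcal C(I)\not\subset B(0,R)\big)\le CR^{-\alpha},\tag{4.6}$$

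$$P\big(vn^2<|\mathcal C(I)|<\infty\big)\le Cv^{-\alpha}.\tag{4.7}$$

*Proof.* We may assume that $R$ is large. Let $\ell$ be maximal with $4r_{2\ell}\le R$, so that $r_\ell\ge c\sqrt R$.

If $\ell<\ell_*$, Proposition 4.6 bounds the probability in (4.6) by $|I|\pi(r_\ell)\le Cr_\ell^{-\alpha_0}$. If $\ell\ge\ell_*$, Proposition 4.8 at level $2\ell$, with $t=1$, bounds it by $r_{2\ell}^{-\alpha_1}$. This proves (4.6) with exponent $\alpha_2=\min(\alpha_0/2,\alpha_1)$.

By Lemma 3.6(c) and Markov's inequality, the probability in (4.7) is at most $CR^{-\alpha_2}+CR^d/v$. Take $R=v^{1/(2d)}$ and $\alpha=\alpha_2/(2d)$. ∎

## 5. Proof of extinction at criticality

*Proof of Theorem 1.2.* By Lemma 2.3, Fatou's lemma and (4.7),

$$P_\theta(v<Z<\infty)\le\liminf_kP(vn^2<|\mathcal C_k|<\infty)\le Cv^{-\alpha}.$$

In the same way, (4.6) gives $P_\theta(\rho>v,\ X\text{ dies out})\le Cv^{-\alpha}$. Lemma 2.1(b) transfers the bound on $Z$ to $\zeta$. This proves (a).

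It follows that $0\le P_\theta(Z>v)-\Psi(\theta)\le Cv^{-\alpha}$. Let $0<\varepsilon=|\theta-\theta'|\le1$. Taking $v=1/\varepsilon$ in (2.3) gives

$$|\Psi(\theta)-\Psi(\theta')|\le C\varepsilon^\alpha+(e^\varepsilon-1)^{1/2}\le C\varepsilon^\alpha.$$

This proves (b). Since $\Psi$ is continuous and vanishes on $(-\infty,\theta_c)$, we conclude that $\Psi(\theta_c)=0$.

For (c), we first note that for every $\theta$,

$$\lim_kP(|\mathcal C_k|=\infty)=\Psi(\theta).\tag{5.1}$$

Indeed, Lemma 2.3(b) bounds the upper limit by $\Psi(\theta)$. Conversely, Lemma 2.3(a) and (4.7) give, for every $v\ge1$,

$$\Psi(\theta)\le\liminf_kP(|\mathcal C_k|>vn^2)\le\liminf_kP(|\mathcal C_k|=\infty)+Cv^{-\alpha}.$$

Now let $\theta_c<\theta'<\theta$. By (5.1), the village graph has $p_c\le p(\theta')$ for large $k$. At parameter $\theta$, Theorem 3.3(a) then gives $n\pi(\infty)\ge(\theta-\theta')/2$. By (3.1) and (5.1), $\Psi(\theta)\ge c(\theta-\theta')$. Let $\theta'\downarrow\theta_c$. ∎

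## 6. Proof of sharpness and linear spread

In this section constants may depend on $\theta$, and we take $\Theta=|\theta|+\theta_c+1$.

### 6.1. The subcritical and critical tails

*Proof of Theorem 1.3(a).* We first work at $p=p(\theta_c)$. By (5.1), $P(|\mathcal C_k|=\infty)\to0$. Hence (4.6) and (3.1) show that, for each integer $R>m$ and all sufficiently large $k$,

$$n\pi(2R)\le CR^{-\alpha/2}.$$

Let $\xi=h/n^2$, and define $\beta$ as in Theorem 3.3(b). By Lemma 3.6(c),

$$\beta\le\pi(2R)+\xi E_p|\mathcal C(a)\cap B(a,2R)|\le\frac Cn\big(R^{-\alpha/2}+hR^d\big).$$

Choose $R$ large, and then $h>0$ small, so that $\beta\le(\theta_c-\theta)/(2n)$ for all large $k$. Then $\beta\le1/2$, and $p'=p(\theta)$ satisfies $p'\le p(1-\beta)$. Theorem 3.3(b) gives

$$\begin{aligned}E_{p'}e^{\xi|\mathcal C(a)|/2}-1&\le\sum_{j\ge1}\frac\xi2e^{\xi j/2}P_{p'}(|\mathcal C(a)|\ge j)\\&\le\xi\sum_{j\ge1}e^{-\xi j/2}P_p(|\mathcal C(a)|\ge j)\\&\le2E_p\big[1-e^{-\xi|\mathcal C(a)|/2}\big]\le2\beta.\end{aligned}$$

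Exploring clusters one after another shows that $|\mathcal C(I)|$ is stochastically dominated by a sum of $|I|$ independent copies of $|\mathcal C(a)|$. For admissible $I$, therefore,

$$E_{p'}\exp\big(h|\mathcal C(I)|/(2n^2)\big)\le(1+2\beta)^{mn}\le C.$$

By Lemma 2.3(a) and Fatou's lemma, $E_\theta e^{hZ/2}\le C$. This gives the upper bound.

For the lower bound, use (2.4) with $q=2$ and $\varepsilon=\theta_c+1-\theta$. It gives $P_\theta(Z>v)\ge\Psi(\theta_c+1)^2e^{-\varepsilon^2v}$. ∎

*Proof of Theorem 1.3(b).* The upper bound is contained in Theorem 1.2. For the lower bound, take $q=\log v$ and $\varepsilon=(v\log v)^{-1/2}$. Theorem 1.2(c) and (2.4) give

$$c\varepsilon\le\Psi(\theta_c+\varepsilon)\le e^{1/2}P_{\theta_c}(Z>v)^{1-1/q}.$$

Since $\varepsilon^{1/(q-1)}$ is bounded below for large $v$, it follows that $P_{\theta_c}(Z>v)\ge c\varepsilon$. ∎

### 6.2. The supercritical phase

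Let $\theta>\theta_c$, and put $\chi=(d-1)/d$.

*Proof of the upper bound in Theorem 1.3(c).* By (5.1) and Proposition 4.6, for all large $k$ and all $\ell<\ell_*$,

$$\Psi(\theta)/2\le mn\pi(r_\ell)\le Cr_\ell^{-\alpha_0}.$$

So $\ell_*$ stays bounded as $k\to\infty$, and Proposition 4.8 applies at a fixed scale $r\ge m$.

Let $\mathcal N_k$ be the number of open cubes $x+(0,1)^d$, $x\in\mathbb Z^d$, that meet $\mathcal C_k$. That proposition gives

$$P(|\mathcal C_k|<\infty,\ \mathcal N_k>v)\le Ce^{-cv^\chi}.$$

By Lemma 2.3(a), $V_\infty\le\liminf_k\mathcal N_k$. With Lemma 2.3(b), this yields

$$P_\theta(V_\infty>v,\ X\text{ dies out})\le Ce^{-cv^\chi}.$$

Finally, Lemma 2.1(a) gives

$$P_\theta(v<Z<\infty)\le e^{-v/2}+P_\theta(V_\infty>v/C,\ X\text{ dies out})\le Ce^{-cv^\chi}.\tag{6.1}$$

∎

An epidemic with a large past and little present mass could die out at small cost, and (6.1) forbids this. Pete (2008) used the same idea to prove isoperimetric inequalities for percolation clusters.

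*Proof of Theorem 1.4.* For integers $j\ge1$, let

$$\sigma_j=\inf\{t:Z_t\ge j+1,\ |X_t|\le\varepsilon j^\chi\}.$$

By (2.2) and (6.1),

$$P_\theta(\sigma_j<\infty)\,e^{-C\varepsilon j^\chi}\le P_\theta(j<Z<\infty)\le Ce^{-cj^\chi}.$$

For small $\varepsilon$, the Borel–Cantelli lemma shows that $\sigma_j=\infty$ for all large $j$. On survival $Z_t\to\infty$, so eventually

$$\frac{dZ_t}{dt}=|X_t|\ge\varepsilon(Z_t-2)^\chi.$$

Integrating gives $Z_t\ge ct^d$, and hence $|X_t|\ge ct^{d-1}$, for large $t$.

By Lemma 2.1(a), almost surely on survival, $Z_t\le CV_t\le C(2\rho_t)^d$ for large $t$. Finally, $X$ is dominated by super-Brownian motion with drift $\theta$ (LPZ, Proposition 2.5). The support of that process grows at most linearly, almost surely [Pinsky (1995); see Section 1.3 of LPZ]. Thus $\rho_t\le Ct$ eventually, and the remaining bounds follow. ∎

*Proof of the lower bound in Theorem 1.3(c).* By Theorem 1.4, for large $T$ the event $\{Z_T>cT^d,\ Z_{2T}\le CT^d\}$ has probability at least $\Psi(\theta)/2$. On this event, $|X_t|\le CT^{d-1}$ at some time $t\in[T,2T]$. Apply (2.2) at the first time after $T$ at which this inequality holds. We obtain

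$$P_\theta(cT^d<Z<\infty)\ge\tfrac12\Psi(\theta)e^{-CT^{d-1}}.$$

Taking $cT^d=v$ completes the proof. ∎
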